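# Simply connected rigid surfaces, and Murphy's law without smooth factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the fundamental group and the Kuranishi space of a smooth surface with ample canonical class can be prescribed independently, subject only to the obvious necessary conditions. In particular, there are simply connected infinitesimally rigid surfaces of general type. This answers a question of Bauer and Catanese.

## 1. Introduction

Write Def(S) for the Kuranishi space of a compact complex manifold S. The manifold is *rigid* if Def(S) has dimension zero, and *infinitesimally rigid* if $H^1(S,T_S)=0$.

**Previous results.** Bauer and Catanese observed that all rigid surfaces of general type then known were aspherical. They asked whether there is an infinitesimally rigid surface of general type that is not a $K(\pi,1)$ [BC, Question 1.5 A]. Frapporti and Gleissner [FG] gave examples in every dimension at least 3 and left the case of surfaces open. The rigid surfaces of Bauer and Pignatelli [BP] are not aspherical, but they are not infinitesimally rigid. To my knowledge, no simply connected rigid surface of general type was known.

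Vakil [V] proved that every singularity of finite type over $\mathbb Z$ occurs in the deformation space of a surface with ample canonical class, but only up to a smooth factor. His theorem therefore produces no rigid surfaces. Böhning, von Bothmer and Pignatelli [BBP] realized $\operatorname{Spec}\mathbb C[t]/(t^2)$ exactly. Paranjape [Pj] showed that every surface over $\overline{\mathbb Q}$ can be expressed as a cover of the plane branched within a rigid divisor; the covering surface need not be rigid.

**Theorem.** *Let $Y_0$ be a smooth connected projective surface defined over $\overline{\mathbb Q}$. Let $B$ be the analytic germ, at a complex point, of a scheme of finite type over $\mathbb Q$. Then there are smooth projective surfaces $S$, with $K_S^2$ arbitrarily large, and surjective morphisms $S\to Y_0$ such that:*

1. *$K_S$ is ample;*
2. *$\pi_1(S)\to\pi_1(Y_0)$ is an isomorphism;*
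3. *$\operatorname{Def}(S)\cong B$.*

Call a group *projective* if it is the fundamental group of a smooth complex projective variety.

**Corollary A.** *Every projective group, including the trivial group, is the fundamental group of infinitely many infinitesimally rigid surfaces with ample canonical class. Every smooth projective surface over $\overline{\mathbb Q}$ is dominated by such a surface.*

**Corollary B.** *A pair $(\Pi,B)$ is isomorphic to $(\pi_1(S),\operatorname{Def}(S))$ for some smooth surface with $K_S$ ample if and only if $\Pi$ is projective and $B$ is a germ as in the Theorem. In particular, every fat point defined over $\overline{\mathbb Q}$ is the Kuranishi space of a simply connected rigid surface.*

The corollaries follow from two standard facts. Every projective group is the fundamental group of a surface over $\overline{\mathbb Q}$, by the Lefschetz theorem, spreading out and Ehresmann's theorem. And canonically polarized surfaces form a Deligne–Mumford stack locally of finite type over $\mathbb Q$.

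**Method.** The starting point is the key idea of Bauer, Catanese, Grunewald and Pignatelli [BCGP, §§3–4]. For a quotient of a product of curves, the fundamental group is an orbifold group modulo the elements with fixed points. Killing an element with an isolated fixed point forces commutation relations, and these can make the surface groups collapse.

We apply this to a product-quotient taken relative to $Y_0$. Its branch fibres form a long staircase, with isolated fixed points over the corners. The corners make all meridians central, so both surface groups collapse completely. They also prevent the branch fibres from moving.

The use of abelian covers and incidence schemes to control deformations comes from [FP, M, V, BBP]. Encoding algebraic numbers by lines goes back to von Staudt.

**Conventions.** $R$ denotes a local Artinian $\mathbb C$-algebra. A *vertex* of a line arrangement is a point on at least two lines. A *deformation* of an arrangement is a deformation of its lines in which concurrent lines stay concurrent.

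Besides textbook results and Faltings' theorem, we use the following.

**(U) Universality** [LV]. For every pointed scheme of finite type over $\mathbb Z$, there is a pointed incidence scheme with a smooth morphism to it. An incidence scheme parametrizes distinct points and distinct lines in $\mathbb P^2$ with prescribed incidences and non-incidences. Four of the points are the standard frame, and all vertices are among the points.

**(N) Nori's lemma** [N, Lemma 1.5]. Let $U\to C$ be a surjective morphism from a smooth connected variety to a smooth curve, with connected general fibre $F$ and reduced fibres. Then $\pi_1(F)\to\pi_1(U)\to\pi_1(C)\to1$ is exact.

**(P) Abelian covers** [P]. Let $q:S\to X$ be a normal $G$-cover of a smooth projective surface, with $G$ an elementary abelian 2-group and with simple normal crossing branch divisor. Label each branch component by its inertia generator. If intersecting components have distinct labels, then $S$ is smooth. For $\chi:G\to\mathbb F_2$, let $\mathcal L_\chi^{-1}$ be the $\chi$-eigensheaf of $q_*\mathcal O_S$. Let $D^\chi$ be the sum of the branch components whose labels $\chi$ kills. When $S$ is smooth,
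$$(q_*T_S)^\chi=T_X(-\log D^\chi)\otimes\mathcal L_\chi^{-1}.$$

## 2. The base surface and a line arrangement

Put $Z=\mathbb P^1\times\mathbb P^1$, $\partial=Z\setminus\mathbb A^2$ and $\infty=(\infty,\infty)$. We regard $\mathbb A^2$ as open in both $Z$ and $\mathbb P^2$. A line is *slanted* if it has the form $y=sx+t$ with $s\ne0$. Its closure in $Z$ is a smooth $(1,1)$-curve meeting $\partial$ only at $\infty$.

### 2.1. The surface Y

Choose two general pencils over $\overline{\mathbb Q}$ in a sufficiently ample linear system on $Y_0$, and blow up their base points. This gives a finite morphism
$$\pi=(x,y):Y\to Z,$$
of degree $e$ say, such that $x$ and $y$ have reduced connected fibres. Let $\Delta$ be the reduced branch curve.

Take a sufficiently ample $H_0$ and a general $H\in|2H_0|$, both over $\overline{\mathbb Q}$. Then:

- $H$ is smooth of genus at least 2, and $2K_Y+H$ is ample;
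- $H^0(\pi^*T_Z(-H))=H^1(T_Y(-H))=0$;
- $\pi|_H$ is an immersion, birational onto a curve $\bar H\not\subset\Delta$.

For the last point, note that the tangent directions killed by $d\pi$ form a family of dimension at most one.

Put $\Theta_0=\Delta\cup\bar H$. Choose the coordinates over $\overline{\mathbb Q}$ so that $\infty\notin\Theta_0$ and $\partial$ meets $\Theta_0$ transversally at smooth points. Let $\mathcal N$ be the line bundle $(\pi^*T_Z|_H)/T_H$.

### 2.2. Encoding B

By (U), there is a line arrangement whose deformation space becomes isomorphic to $B\times(\mathbb C^k,0)$, for some $k$, after multiplication by a smooth germ. Indeed, releasing the frame and forgetting the marked points only changes smooth factors.

Add a general line through each triple point, and then sufficiently many general lines. Each addition multiplies the deformation space by a smooth germ. We get an arrangement $\mathcal M$ with no point of multiplicity exactly three, and with deformation space $B\times(\mathbb C^k,0)$ for a new $k$.

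After a general projective transformation, the lines of $\mathcal M$ are slanted with distinct slopes. They meet $\Theta_0$ transversally at smooth points, and no vertex lies on $\Theta_0$.

A line $y=s_\ell x+t_\ell$ has as coordinates the values $s_\ell c+t_\ell$ at two general rational numbers $c$. Choose $k$ of these functions, $F_i=s_{\ell_i}c_i+t_{\ell_i}$, that restrict to coordinates on $\{0\}\times\mathbb C^k$. Move $\mathcal M$ slightly along this factor so that all $F_i(\mathcal M)$ are algebraic. Set $P_i=(c_i,F_i(\mathcal M))$. The map $(\mathrm{pr}_B,F_1,\dots,F_k)$ is a local isomorphism, so:

> **(2.1)** The space of deformations of $\mathcal M$ in which each $\ell_i$ passes through the fixed point $P_i$ is isomorphic to $B$.

If $B$ is a reduced point, one can simply take $\mathcal M=\varnothing$.

Let $\Theta\subset\mathbb P^2$ be the union of $\mathcal M$, the line at infinity and the closure of $\Theta_0\cap\mathbb A^2$. Choose more than $\deg\mathcal N+H\cdot\pi^*\partial$ algebraic points of $\bar H\cap\mathbb A^2$ that are smooth on $\Theta$. These points and the $P_i$ are the *pins*. All pins are smooth points of $\Theta$.

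Let $K=\mathbb Q(\theta)$ be a number field over which $\bar H$ and all pins are defined, with $\theta\notin\mathbb Q$ an algebraic integer.

### 2.3. A small rigid arrangement

Call a line *clean* if it is slanted and meets $\Theta$ only transversally at smooth points. A general line through any given point that is not a singular point of $\Theta$ is clean.

By Faltings' theorem, $\bar H(K)$ is finite. Choose a clean $K$-line $\Lambda$ missing $\bar H(K)$ and the pins, and choose $J\in\Lambda\cap\bar H$. Since $J$ is not $K$-rational, $\Lambda$ is the only $K$-line through $J$.

Choose a general $K$-point $O$ and general $K$-lines $w_2,w_3$ through it. Let $w_1$ be the line through $O$ with a small rational slope $s\neq0$. Take affine coordinates $(u,v)$ over $K$ on $\mathbb P^2\setminus\Lambda$ in which
$$w_1=\{u=0\},\qquad w_2=\{v=0\},\qquad w_3=\{u+v=0\},$$
and put $w_4=\{v=\theta u\}$.

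The *limit lines* are $w_1,\dots,w_4$, the line $OJ$, and the lines $OP$ for the pins $P$. By generality, for all small $s\ne0$ they are distinct and clean. Apart from $OJ$, they meet $\Lambda$ outside $\Theta$. For the limit lines other than $w_1$, these properties also hold at $s=0$.

For a finite set $A\subset K$, let $\mathcal R_A$ consist of $\Lambda$, $w_4$ and the lines
$$u=a,\qquad v=a,\qquad u+v=a\qquad(a\in A).$$

**Lemma 1.** *Let $F\subset K$ be a finite set containing a nonzero element, with $|a|<\varepsilon$ for all $a\in F$. There are sets $A\supset F\cup\{0\}$ of arbitrarily large even cardinality, with $|a|<2\varepsilon$ for all $a\in A$, having the following property. Every deformation of $\mathcal R_A$ over $R$ equals $g\mathcal R_A$ for a unique $g\in PGL_3(R)$ reducing to the identity.*

*Proof.* Let $A_0$ be the set of values $p(\theta)$, where $p\in\mathbb Z[t]$ has degree at most $[K:\mathbb Q]$ and coefficients bounded by $M$ in absolute value. Choose positive integers $M,d$ so that the minimal polynomial of $\theta$ is allowed and $dF\subset A_0$. For a large integer $m$, put $\delta=1/(dm)$ and
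$$A=\delta A_0\cup\{ja/m: a\in F,\ 1\le j\le m\}.$$
If $|A|$ is odd, add the least positive multiple of $\delta$ not in $A$.

Given a deformation, a unique $g$ normalizes the four lines $\Lambda$, $u=0$, $v=0$, $u+v=\delta$ to be constant. The concurrences on $\Lambda$ and at the points $(a,0)$ and $(0,a)$ show that the deformed lines are
$$u=\alpha(a),\qquad v=\alpha(a),\qquad u+v=\alpha(a),\qquad v=\tilde\theta u,$$
for a single function $\alpha:A\to R$ with $\alpha(\delta)=\delta$.

The concurrences at $(a,b)$ and $(a,\theta a)$ give $\alpha(a+b)=\alpha(a)+\alpha(b)$ and $\alpha(\theta a)=\tilde\theta\alpha(a)$ whenever the arguments lie in $A$. Hence $\alpha(\delta p(\theta))=\delta p(\tilde\theta)$ for every allowed $p$. The minimal polynomial is separable, so $\tilde\theta=\theta$. Additivity now gives $\alpha(a)=a$ throughout $A$. ∎

### 2.4. The full arrangement

Fix a small $\varepsilon>0$. Through each pin choose four $K$-lines, each containing two $K$-points with $|u|,|v|<\varepsilon$. Call these the *pin lines*. Apply Lemma 1 to the set of coordinates of these points, and put $n=|A|$. Each pin line then passes through two vertices of $\mathcal R_A$.

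As $\varepsilon\to0$, the pin lines and the lines of $\mathcal R_A\setminus\{\Lambda\}$ tend to limit lines, uniformly in $n$. An intersection point of two of them with different limits is an *inner vertex*. Inner vertices are $K$-points and tend to $O$.

Join $J$ to every inner vertex of multiplicity at least three. Each joining line contains only one $K$-point, so it contains only one inner vertex. The point $O$ already has multiplicity at least four, so the joining line $OJ$ is optional.

Let $\mathcal A$ consist of $\mathcal M$, $\mathcal R_A$, the pin lines and the joining lines. Put
$$\Psi=\{\,\{u=a\}:a\in A\}=\{\psi_0,\dots,\psi_{n-1}\},\qquad \Phi=\mathcal A\setminus\Psi,\qquad r=|\mathcal A|.$$
Include or omit $OJ$ so that $|\Phi|$ is odd. Then $r$ is odd and $r=O(n^2)$.

Lines with the same limit meet only at a pin, at $J$, or at one of the three points $w_i\cap\Lambda$ with $i\le3$. Lines with different limits meet near $O$. For small $\varepsilon$ we therefore have:

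> **(2.2)** The lines of $\mathcal A$ are slanted, have distinct slopes, and meet $\Theta_0$ transversally at smooth points. No vertex has multiplicity exactly three, and none lies on $\Delta$. The vertices on $\bar H$ are $J$ and the pins on $\bar H$, and each of these lies on at least four lines.

The parameters are chosen in this order: $s$ is small, then $\varepsilon$ is small, then $n$ is large.

## 3. The staircase

### 3.1. Geometry

As $s\to0$, the closure of $w_1$ in $Z$ tends to the union of a horizontal line and $\{x=\infty\}$. So $w_1$ meets $\bar H$ at a point whose $x$-coordinate tends to infinity. Let $Q$ be the nearby point of $\psi_0\cap\bar H$, and let $x_0$ be its $x$-coordinate.

Put $N=2^n$, and consider any alternating word
$$\phi^{(0)},\psi^{(0)},\phi^{(1)},\psi^{(1)},\dots,\phi^{(N-1)}\qquad(\phi^{(i)}\in\Phi,\ \psi^{(i)}\in\Psi).$$
Define $y_i$ and $x_{i+1}$ by the conditions $(x_i,y_i)\in\phi^{(i)}$ and $(x_{i+1},y_i)\in\psi^{(i)}$. These points are the *corners*. The *staircase lines* are $V_i=\{x=x_i\}$ and $W_i=\{y=y_i\}$, in the order $V_0,W_0,V_1,\dots,W_{N-1}$.

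**Lemma 2.** *The staircase lines are distinct. They meet $\Theta_0\cup\mathcal A$ transversally at smooth points, except at $Q$, where $V_0,\psi_0,\bar H$ form an ordinary triple point. A point $V_i\cap W_j$ lies on $\Theta_0\cup\mathcal A$ only if it is a corner.*

*Proof.* The conditions imposed at $s=0$ in §2.3, together with $\infty\notin\Theta_0$, give a constant $C>1$ with the following properties. It is independent of $s,\varepsilon,n$ when these are chosen in the stated order.

(a) $\Theta_0$ misses $\{|x|,|y|\ge C\}$. The lines $x=c$ and $y=c$ with $|c|\ge C$ meet it transversally at smooth points.

(b) Every affine singular point of $\Theta_0\cup\mathcal A$ has $|y|<C$. It also has $|x|<C$, unless it lies in $\psi\cap\Theta_0$ for some $\psi\in\Psi$.

(c) On a line of $\Phi$, $|x|\ge C$ implies $C^{-1}\le|y/x|\le C$. On a line of $\Psi$, $|y|\ge C$ implies $|s|/2\le|y/x|\le2|s|$.

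For small $s$, the number $|x_0|$ is as large as we wish. By (c), the sequences $|x_i|$ and $|y_i|$ grow at each step by a factor of at least $1/(2C|s|)>4C^2$. So the lines are distinct. By (a) and (c), the point $(x_i,y_j)$ is not on $\Theta_0$. It lies on a line of $\Phi$ only if $i=j$, and on a line of $\Psi$ only if $i=j+1$.

By (b), no $W_i$ contains a singular point. For $i\ge1$, the number $|sx_i|\ge|y_{i-1}|/2$ is large, so $V_i$ meets every line of $\Psi$ where $|y|>C$. Hence $V_i$ contains no singular point either.

Finally, all the points $V_0\cap\psi$ approach $Q$ as $\varepsilon\to0$. In a neighbourhood of size independent of $\varepsilon$, the line $V_0$ meets $\Theta_0$ only at $Q$. So $Q$ is the only singular point on $V_0$. ∎

### 3.2. Labels

Put
$$G=\Big(\mathbb F_2^{\mathcal A}\big/\big\langle\textstyle\sum_{\ell\in\mathcal A}\ell\big\rangle\Big)\oplus\mathbb F_2h .$$
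Label $\ell\in\mathcal A$ by its class, $H$ by $h$, and $V_0$ by $h+\psi_0$. Label the other staircase lines by requiring that the three labels at each corner sum to zero.

We now choose the word. List all subsets of $\{2,\dots,n-1\}$ as $I_0=\varnothing,I_1,\dots$, so that $I_j$ and $I_{j+1}$ differ in a single element $t(j)$. This is a Gray code. Divide the staircase into $2^{n-2}$ blocks of eight lines. Assign to block $j$ a pair $(\phi,\phi')\in\Phi^2$, and use in that block the word
$$\phi,\ \psi_0,\ \phi',\ \psi_1,\ \phi,\ \psi_0,\ \phi',\ \psi_{t(j)}.$$
The final letter is omitted in the last block. With $g_j=h+\psi_0+\sum_{t\in I_j}(\psi_1+\psi_t)$, the labels in block $j$ are as follows. Even positions are vertical.

| position | label | corners on |
|---|---|---|
| 0 | $g_j$ | $\psi_{t(j-1)},\ \phi$ |
| 1 | $g_j+\phi$ | $\phi,\ \psi_0$ |
| 2 | $g_j+\phi+\psi_0$ | $\psi_0,\ \phi'$ |
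| 3 | $g_j+\phi+\phi'+\psi_0$ | $\phi',\ \psi_1$ |
| 4 | $g_j+\phi+\phi'+\psi_0+\psi_1$ | $\psi_1,\ \phi$ |
| 5 | $g_j+\phi'+\psi_0+\psi_1$ | $\phi,\ \psi_0$ |
| 6 | $g_j+\phi'+\psi_1$ | $\psi_0,\ \phi'$ |
| 7 | $g_j+\psi_1$ | $\phi',\ \psi_{t(j)}$ |

The first and last staircase lines have only one corner.

Put $T=2^{n/2}$, and identify the set of blocks with $\mathbb F_2^{n-2}$ through the $I_j$. We choose the pairs so that:

> **(3.1)** Every pair occurs at least $T$ times in every affine hyperplane of $\mathbb F_2^{n-2}$, and $\phi\ne\phi'$ in block 0.

To see that this is possible, choose the pairs independently and uniformly at random. There are at most $2^nr^2$ counts to control, each with mean at least $2^{n-3}/r^2$. By Chernoff's bound, a count falls below half its mean with probability at most $\exp(-2^{n-6}/r^2)$. Since $r=O(n^2)$, for large $n$ some choice makes all counts exceed $T+1$. Then alter block 0 if necessary.

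**Lemma 3.** *All labels are distinct and nonzero. The vertical labels sum to zero, and so do the horizontal labels.*

*Proof.* Both sums vanish in each block. The listed representatives involve at most two elements of $\Phi$, and $|\Phi|>4$. So two of them agree in $G$ only if they agree before taking the quotient. The coefficients of $\psi_2,\dots,\psi_{n-1}$ determine the block, and the eight entries of a block are distinct. Every staircase label involves $h$. It could equal $h$ only in position 3 of block 0 with $\phi=\phi'$, which is excluded. ∎

Given $\chi:G\to\mathbb F_2$, call a labelled curve *active* if $\chi$ is nonzero on its label.

**Lemma 4.** *Let $\chi\ne0$. At least $T$ vertical and at least $T$ horizontal staircase lines are active. For each $\ell\in\mathcal A$, at least $T$ active staircase lines have no corner on $\ell$.*

*Proof.* The values of $\chi$ on block $j$ depend only on the pair and on $\chi(g_j)$, which is an affine function of $I_j$. By (3.1), every attained value of $\chi(g_j)$ occurs with every pair at least $T$ times. So it suffices to find one active line in each of the five families below.

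Suppose that a family has no active line. Then $\chi(g_j)$ is a constant $c$, so $\chi(\psi_t)=\chi(\psi_1)$ for all $t\ge1$. Write $p_i=\chi(\psi_i)$.

- *Positions 0, 2, 4, 6 (vertical).* We get $c=0$ and $\chi(\phi)=p_0=p_1$ for all $\phi$. So $\chi$ is constant on $\mathcal A$, and the constant is zero because $r$ is odd.
- *Positions 1, 3, 5, 7 (horizontal).* We get $\chi(\phi)=p_0=p_1=c$ for all $\phi$. Again the constant is zero.
- *Positions 0, 3, 4, 7 (for $\ell=\psi_0$).* We get $c=p_1=0$ and $p_0=\chi(\phi)+\chi(\phi')$ for all pairs. So $p_0=0$ and $\chi$ is constant on $\Phi$. The constant is zero because $|\Phi|$ is odd.
- *Positions 1, 2, 5, 6 (for $\ell=\psi_t$, $t\ge1$).* We get $\chi(\phi)=c$ for all $\phi$, and $p_0=p_1=0$. Then $c=0$ because $|\Phi|$ is odd.
- *All positions in the blocks whose pair avoids $\ell$ (for $\ell\in\Phi$).* We get $c=0$ and $\chi=0$ on $\mathcal A\setminus\{\ell\}$. The relation in $G$ gives $\chi(\ell)=0$.

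In each case $\chi$ vanishes on $\mathcal A$ and on $g_0=h+\psi_0$. So $\chi=0$, a contradiction. ∎

## 4. The surface S

Let $D\subset Y$ be the sum of $H$ and the pullbacks of all lines of $\mathcal A$ and of the staircase. These lines meet $\Delta$ transversally at smooth points, so their pullbacks are smooth. The pullbacks are connected because they are ample or are fibres.

By (2.2) and Lemma 2, all singularities of $D$ are ordinary multiple points at which $\pi$ is étale. The points of multiplicity exactly three are those over the corners and the point of $H$ over $Q$. We call them *triple points*. A staircase curve contains no singular points of $D$ other than nodes and triple points.

By Lemma 3, the vertical and horizontal labels define $G$-covers $C_1\to\mathbb P^1$ and $C_2\to\mathbb P^1$. Let $Y^\sharp\to Y$ be the $G$-cover given by square roots of the ratios of the equations of the lines of $\mathcal A$, and of the equation of $H\in|2H_0|$. The normalization of the relative product-quotient
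$$\big(Y^\sharp\times_Z(C_1\times C_2)\big)\big/\{(\gamma_0,\gamma_1,\gamma_2)\in G^3:\gamma_0+\gamma_1+\gamma_2=0\}$$
is a $G$-cover of $Y$, branched on $D$ with the given labels. It is connected because the labels generate $G$.

Let $\sigma:X\to Y$ be the blow-up of all points $p$ at which $D$ has multiplicity $k_p\ge3$. Let $q:S\to X$ be the normalized pullback of this cover, with branch divisor $D_X$, and put $f=\sigma q$.

The label of the exceptional curve $E_p$ is the sum of the labels through $p$. It is zero at the triple points and over $\infty$, so those $E_p$ are unbranched. At every other $p$, the labels through $p$ are linearly independent, so their sum is nonzero and differs from each of them. By (P), $S$ is smooth.

**Proposition 5.** *$K_S$ is ample, and $K_S^2\ge2^{r-2}$.*

*Proof.* We have $2K_S=q^*P$, where $P=2K_X+D_X$. Put $\delta_p=1$ if $E_p$ is branched, and $\delta_p=0$ otherwise. Then $P\cdot E_p=k_p-2-\delta_p>0$.

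Let $C'$ be the strict transform of a component $C$ of $D$. A point of multiplicity $k$ on $C$ contributes $k-1$ to $(D-C)\cdot C$, so
$$P\cdot C'\ge(2K_Y+C)\cdot C+\#(C\cap\operatorname{Sing}D).$$
The first term is bounded independently of $n$, and the second is at least $N$. So $P\cdot C'>0$.

Finally, $P$ is the sum of $\sigma^*(2K_Y+H)$ and an effective divisor supported on $\sigma^{-1}(D)$. Hence $P$ is positive on all other curves, and $P^2>0$. The Nakai–Moishezon criterion gives ampleness, and $K_S^2=2^{r-2}P^2$. ∎

## 5. The fundamental group

**Proposition 6.** *$f_*:\pi_1(S)\to\pi_1(Y)$ is an isomorphism.*

*Proof.* Put $U=Y\setminus D$. Let $\Gamma$ be the quotient of $\pi_1(U)$ by the squares of the meridians of the components of $D_X$ and by the meridians of the unbranched $E_p$. The conjugates of these elements are exactly the meridians of the components of $S\setminus f^{-1}(U)$. Van Kampen's theorem therefore gives
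$$\pi_1(S)=\ker(\Gamma\to G).$$
This is the analogue of the formula $\mathbb H/\operatorname{Tors}(\mathbb H)$ of [BCGP].

*Step 1: triple points.* The local fundamental group at a triple point $p$ is generated by three meridians whose product is the meridian of $E_p$. In $\Gamma$ they satisfy
$$\mu_1^2=\mu_2^2=\mu_3^2=\mu_1\mu_2\mu_3=1.\tag{5.1}$$
So the local group has abelian image in $\Gamma$.

*Step 2: a fibre generates $\Gamma$.* Apply (N) to $x:U\to\mathbb P^1\setminus\{x_0,\dots,x_{N-1}\}$. The image $\Gamma_x\subset\Gamma$ of the fundamental group of a general fibre is normal. The quotient $\Gamma/\Gamma_x$ is normally generated by the meridians of the vertical curves.

The meridians of all other components of $D$ lie in $\Gamma_x$, since these components meet the general fibre. Each vertical curve contains a triple point, so by (5.1) its meridians lie in $\Gamma_x$ too. Thus $\Gamma_x=\Gamma$.

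*Step 3: staircase meridians are central.* Let $V$ be a vertical component of $D$, and let $\mathcal T$ be a thin tubular neighbourhood of $V$. It contains a general fibre, so $\pi_1(\mathcal T\setminus D)$ surjects onto $\Gamma$.

Let $V^\circ$ be $V$ minus small discs around the singular points of $D$. By van Kampen's theorem, $\pi_1(\mathcal T\setminus D)$ is generated by the group of a punctured disc bundle over $V^\circ$ and by the local groups at those singular points. The meridian of $V$ is central in the first group. It belongs to each local group, and these have abelian images in $\Gamma$, since the points are nodes or triple points. Hence the meridian of $V$ is central in $\Gamma$.

Steps 2 and 3 apply equally to the horizontal curves.

*Step 4: conclusion.* Every line of $\mathcal A$ carries a corner, so by (5.1) its meridian $\mu_\ell$ is central. The triple point over $Q$ then shows that $\mu_H$ is central.

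Thus $\Xi=\ker(\Gamma\to\pi_1(Y))$, which is generated by the meridians, is a central elementary abelian 2-group. Applying (5.1) along the staircase shows that $\Xi$ is generated by $\mu_H$ and the $\mu_\ell$. The unbranched exceptional curves over $\infty$ give $\prod_\ell\mu_\ell=1$. So $|\Xi|\le|G|$, and the surjection $\Xi\to G$ is an isomorphism. Therefore $\Gamma=\Xi\times\pi_1(S)$, and $\pi_1(S)$ maps isomorphically to $\Gamma/\Xi=\pi_1(Y)$. ∎

## 6. All deformations are equivariant

**Proposition 7.** *$H^1(S,T_S)^\chi=0$ for every $\chi\ne0$.*

*Proof.* By (P) and Serre duality, we must show that $H^1(X,\mathcal E)=0$, where
$$\mathcal E=\Omega^1_X(\log D^\chi)\otimes K_X\otimes\mathcal L_\chi .$$
By duality for the finite map $q$, the sheaf $\mathcal E$ is a direct summand of $q_*(\Omega^1_S\otimes K_S)$.

*Step 1: $R^1\sigma_*\mathcal E=0$.* The curves contracted by $f$ are smooth and disjoint. Let $F$ be one of them, so that $F^2<0$ and $K_S\cdot F>0$. For $j\ge0$, the bundle $\Omega^1_S\otimes K_S(-jF)|_F$ is an extension of the line bundles
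$$K_F\otimes K_S(-jF)|_F\qquad\text{and}\qquad K_F\otimes\mathcal O_F(-(j+2)F).$$
Both have degree greater than $2g(F)-2$. The theorem on formal functions gives $R^1f_*(\Omega^1_S\otimes K_S)=0$. So it remains to show that $H^1(Y,\sigma_*\mathcal E)=0$.

*Step 2: a subsheaf of finite colength.* Let $m_p$ be the number of active components of $D$ through $p$. By construction,
$$\mathcal L_\chi=\sigma^*L-\sum_p\lfloor m_p/2\rfloor E_p,\qquad L=\pi^*\mathcal O(a,b)+\eta H_0,\quad\eta\in\{0,1\},$$
where $2L$ is linearly equivalent to the sum of the active components. Lemma 4 gives $a,b\ge T/2$. With $M=K_Y+L$ we have
$$K_X+\mathcal L_\chi=\sigma^*M+\sum_p\big(1-\lfloor m_p/2\rfloor\big)E_p.\tag{6.1}$$

Over a corner, $m_p$ is 0 or 2. For an inactive component $C$ of $D$, let $\tau_C$ be the set of points of $C$ over corners with $m_p=2$. Let $\Sigma$ be the set of blown-up points that are not over corners, and put $\mathcal I=\prod_{p\in\Sigma}\mathfrak m_p^{\,r}$. Then $|\Sigma|=O(r^2)$, and $\mathcal I$ has colength $O(r^4)$.

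Write $s_C$ for a local equation of $C$, and define
$$\mathcal F=\mathcal I\cdot\Big(\Omega^1_Y+\sum_{C\text{ inactive}}\mathcal I_{\tau_C}\,\frac{ds_C}{s_C}\Big)\otimes M.$$
We claim that $\mathcal F\subset\sigma_*\mathcal E$. The pullback of $ds_C/s_C$ has at most a simple pole along $E_p$. Over a corner with $m_p=0$, this pole is allowed by (6.1). Over a corner with $m_p=2$, it is cancelled by $\mathcal I_{\tau_C}$. At $p\in\Sigma$, the factor $\mathcal I$ suffices because $m_p\le r+1$.

The two sheaves agree away from the blown-up points. So it is enough to show that $H^1(\mathcal F)=0$.

*Step 3: vanishing.* Taking residues maps $\mathcal F$ onto
$$\bigoplus_{C\text{ inactive}}M|_C\big(-\tau_C-r(\Sigma\cap C)\big).\tag{6.2}$$
The kernel contains $\mathcal I\,\Omega^1_Y\otimes M$ with finite colength.

Since $\pi$ is finite, there is a constant $c$, independent of $n$ and $\chi$, with two properties. The bundle $\pi^*\mathcal O(c,c)$ is very ample. And $\Omega^1_Y\otimes K_Y(\eta H_0)\otimes\pi^*\mathcal O(a',b')$ is globally generated with vanishing $H^1$ whenever $a',b'\ge c$.

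The sections of the $m$-th power of a very ample bundle surject onto every subscheme of length at most $m$. Since $a,b\ge T/2$ and $T/r^4\to\infty$, we get $H^1(\mathcal I\,\Omega^1_Y\otimes M)=0$ for large $n$. So the kernel has vanishing $H^1$.

By adjunction, the summand of (6.2) indexed by $C$ has vanishing $H^1$ provided that
$$L\cdot C-|\tau_C|>C^2+r|\Sigma|.\tag{6.3}$$
The right side is $O(r^3)$. We bound the left side in three cases.

- If $C=H$, then $\tau_C=\varnothing$ and $L\cdot C\ge T/2$.
- If $C$ is a staircase curve, then $|\tau_C|\le2e$ and $L\cdot C\ge eT/2$.
- Let $C=\pi^*\ell$ with $\ell\in\mathcal A$. Each active staircase line contributes $e/2$ to $L\cdot C$. Each corner under $\tau_C$ accounts for $e$ points and lies on two active staircase lines. A staircase line meets $\ell$ only once. The last assertion of Lemma 4 therefore gives $L\cdot C-|\tau_C|\ge eT/2$.

So (6.3) holds for large $n$, uniformly in $\chi$. ∎

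## 7. The Kuranishi space

Let $\mathbf D$ be the functor of deformations of $X$ together with the components of $D_X$. Extending the cover gives a natural map $\mathbf D\to\operatorname{Def}(S)$. On tangent and obstruction spaces it is the inclusion
$$H^i(T_X(-\log D_X))=H^i(T_S)^G\subset H^i(T_S),\qquad i=1,2;$$
see [FP], [M, §3] and [BBP, §2]. It is injective on obstructions and, by Proposition 7, bijective on tangent spaces. Both functors are prorepresentable because $H^0(T_S)=0$. Hence $\mathbf D\cong\operatorname{Def}(S)$.

The $(-1)$-curves $E_p$ extend uniquely to any deformation and can be blown down in the family. So an element of $\mathbf D(R)$ is a deformation $\mathcal Y$ of $Y$ together with deformations of the components of $D$, such that the components through each blown-up point still pass through a common section.

**Proposition 8.** *$\mathbf D\cong B$ as functors on local Artinian algebras.*

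*Proof.* Define $\iota:B\to\mathbf D$ as follows. Deform $\mathcal M$ as in (2.1). Keep $Y$, $\pi$, $H$ and the other lines of $\mathcal A$ constant. Construct the staircase from $x_0$ by the same word, and pull back to $Y$. All multiple points persist.

We construct a left inverse $\kappa$ of $\iota$ that is injective on tangent spaces. This suffices. On complete local rings, $\kappa^*$ is then surjective, and it is injective because $\iota^*\kappa^*=\mathrm{id}$.

*Step 1: $\pi$ deforms.* Take an element of $\mathbf D(R)$, and let $\mathcal V_i$ be the deformed vertical curves. The line bundle $\mathcal O(\mathcal V_0-\mathcal V_1)$ is trivial on $Y$ and on $\mathcal V_2$. By the Lefschetz theorem, $H^1(\mathcal O_Y)\to H^1(\mathcal O_{\pi^*V_2})$ is injective. Induction on the length of $R$ shows that the bundle is trivial on $\mathcal Y$.

So $\mathcal V_0$ and $\mathcal V_1$ span a pencil $\mathcal Y\to\mathbb P^1_R$ deforming $x$. This map is constant on each $\mathcal V_i$, because $H^0(\mathcal O_{\mathcal V_i})=R$. Hence each $\mathcal V_i$ is a fibre.

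The same holds for $y$. We get a deformation $\tilde\pi:\mathcal Y\to Z_R$ of $\pi$, unique up to infinitesimal automorphisms of the two factors.

*Step 2: the other curves remain pullbacks.* Let $\mathcal C_\ell$ be the deformation of $\pi^*\ell$, for $\ell\in\mathcal A$. Suppose that it contains the full $\tilde\pi$-preimages of three $R$-points that lift distinct points of $\ell\setminus\Delta$. Let $\tilde\ell$ be the $(1,1)$-curve through these points. Then $\mathcal C_\ell=\tilde\pi^*\tilde\ell$. Indeed, at each small extension the difference is a section of the normal bundle of $\pi^*\ell$. That bundle has degree $2e$, while the section has $3e$ zeros.

For $\ell\in\Phi$, use three corners on $\ell$. For the line $u=a$ of $\Psi$, use a corner, the point $\infty$, and the point $(u,v)=(a,0)$. Each of the last two points lies on two lines of $\Phi$, which have already been treated. So the hypothesis holds for every $\ell$.

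The curves $\tilde\ell$ pass through a common lift of $\infty$, which we normalize to be $\infty$. They are then lines in $\mathbb A^2_R$, and they form a deformation of $\mathcal A$.

*Step 3: definition of $\kappa$.* By Lemma 1, the deformation of $\mathcal R_A$ is $g\mathcal R_A$ for a unique $g\in PGL_3(R)$ reducing to the identity. Each pin line passes through two vertices of $\mathcal R_A$. So the pin lines, and hence the pins, are also moved by $g$.

Applying $g^{-1}$ to the deformation of $\mathcal M$ therefore gives an element of $B(R)$, by (2.1). The remaining freedom in $\tilde\pi$ consists of affine maps in $x$ and in $y$, which are absorbed by $g$. So this defines a natural map $\kappa:\mathbf D\to B$, and $\kappa\iota=\mathrm{id}$.

*Step 4: $\kappa$ is injective on tangent spaces.* Let $R=\mathbb C[t]/(t^2)$, and take a deformation killed by $\kappa$. Write $g=1+t\xi$, where
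$$\xi=(a_0+a_1x+a_2y)\partial_x+(b_0+b_1x+b_2y)\partial_y+(c_1x+c_2y)(x\partial_x+y\partial_y).$$
Modulo vector fields regular on $Z$, this equals
$$y(a_2+c_2x)\partial_x+x(b_1+c_1y)\partial_y .$$
So $\xi$ has at most simple poles along $\partial$, and it defines a section $\xi_H$ of $\mathcal N(\pi^*\partial)$.

The deformation of the immersion $H\to Z$ defines a section $\nu\in H^0(\mathcal N)$. The deformed curve passes through the moved pins, so $\nu=\xi_H$ at every pin on $\bar H$. There are more such pins than $\deg\mathcal N(\pi^*\partial)$. Hence $\nu=\xi_H$, and in particular $\xi_H$ has no poles.

The curve $\bar H$ meets $\{y=\infty\}$ transversally in at least two points, and $\partial_x$ generates $\mathcal N$ there. So $a_2+c_2x$ has two distinct zeros, and $a_2=c_2=0$. In the same way, $b_1=c_1=0$. Thus $\xi$ is affine in each variable separately. After changing the normalization of $\tilde\pi$, we may assume that $\xi=0$, and then $\nu=0$.

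First-order deformations of the triple $(Y,H,\pi)$ with fixed target are classified by $H^0(\mathcal Q)$, where $\mathcal Q=\pi^*T_Z/T_Y(-\log H)$. There is an exact sequence
$$0\to(\pi^*T_Z/T_Y)(-H)\to\mathcal Q\to\mathcal N\to0 .$$
The left term has no nonzero sections, by the two vanishings in §2.1. Since $\nu=0$, the deformation of $(Y,H,\pi)$ is trivial.

The lines of $\mathcal R_A$ and the pin lines are constant because $\xi=0$. The lines of $\mathcal M$ are constant because the deformation is killed by $\kappa$. The points $J\in\Lambda\cap\bar H$ and $Q\in\psi_0\cap\bar H$ are then constant. So the joining lines are constant. The staircase lines are constant too, one after another, starting from $V_0$. The whole deformation is trivial. ∎

**Proof of the Theorem.** Compose $f$ with the blow-down $Y\to Y_0$. Proposition 5 gives (1), and shows that $K_S^2\to\infty$ as $n\to\infty$. Proposition 6 gives (2). By Proposition 8, the germs $\operatorname{Def}(S)$ and $B$ are formally isomorphic. By Artin's approximation theorem they are analytically isomorphic, which is (3). ∎
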